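\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\poly}{poly}

\title{Degree Reduction for Hyperbolic Polynomials,\\ and a Hyperbolic Relaxation that Decides Satisfiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

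\begin{abstract}
In 2015, Lee, Raghavendra and Steurer proved that no semidefinite relaxation of polynomial size can tell satisfiable 3-CNF formulas from formulas that are far from satisfiable. Semidefinite programs are the hyperbolic programs that come from the determinant, and many theorems about determinants, including the Kadison--Singer theorem, hold for all hyperbolic polynomials.

We show that this lower bound does not. We prove two results.
\begin{itemize}
\item The first is a degree reduction theorem. Every homogeneous Pick function of $N$ variables agrees on $[\delta,1]^N$, up to a factor $e^{\pm\epsilon}$, with a ratio $p/q$ for which $p+tq$ is homogeneous and real stable of degree $\poly(N,1/\epsilon,\log(1/\delta))$. This covers Schur complements of any size and the barrier ratios $h/D_vh$ of hyperbolic polynomials of any degree.
\item The second is that every set $X\subseteq\{0,1\}^n$ has a hyperbolic relaxation of degree $\poly(n)$, without extra variables, that misses every face of the cube that $X$ misses. In particular, one hyperbolic feasible region of polynomial degree and dimension decides satisfiability of all 3-CNF formulas on $n$ variables.
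\end{itemize}
The polynomials have exponentially many coefficients and the gap in the second result is exponentially small. The results therefore concern expressive power, and they do not give an efficient algorithm.
\end{abstract}

\section{Introduction}

Hyperbolic polynomials entered optimization through G\"uler \cite{Gul97}, who observed that their cones support interior point methods. The main example is the determinant, whose cone consists of the positive semidefinite matrices. Much of what is known about the determinant has since been proved for the whole class. Br\"and\'en \cite{Bra18} did this for the Kadison--Singer theorem of Marcus, Spielman and Srivastava \cite{MSS15}. Zhang and Zhang \cite{ZZ23} did it for the versions with a variance bound and with a strongly Rayleigh distribution. Their barrier argument rests on the concavity of the ratio $h/D_vh$, where $D_v$ is a directional derivative.

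These extensions raise the question of how much larger the hyperbolic class really is. The generalized Lax conjecture predicted that it has no new cones. The conjecture was recently refuted, even with extra variables allowed.

\begin{theorem}[\cite{Ope26a,Ope26b}]\label{thm:lax}
Some hyperbolicity cone is not a linear image of a section of a positive semidefinite cone.
\end{theorem}

Theorem~\ref{thm:lax} does not say whether the new cones help with any combinatorial problem. The standard way to pose that question is through relaxations. A relaxation of Max-3SAT on $n$ variables is one convex set that contains a point for every assignment. A formula enters only through the linear objective, which at each such point equals the fraction of satisfied clauses. Semidefinite relaxations are provably weak in this model.

\begin{theorem}[\cite{LRS15}]\label{thm:lrs}
For every $s>7/8$ there is $\alpha>0$ with the following property. Every semidefinite relaxation of Max-3SAT on $n$ variables of size at most $n^{\alpha\log n/\log\log n}$ gives the value $1$ to some formula in which no assignment satisfies more than an $s$ fraction of the clauses.
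\end{theorem}

Exponential lower bounds for semidefinite relaxations of constraint satisfaction problems \cite{KL26} and for the matching polytope \cite{Ope26c} have now followed. The size of a matrix corresponds to the degree of a hyperbolic polynomial, so we ask:
\begin{center}
\emph{What can a hyperbolic polynomial of polynomial degree express?\\ Does Theorem~\ref{thm:lrs} extend to hyperbolic programs?}
\end{center}

\subsection{Our results}

We answer the first question for ratios such as $h/D_vh$, and we deduce that the answer to the second is no. We begin with notation.

A homogeneous $h\in\R[x_1,\dots,x_m]$ is \emph{hyperbolic} in direction $e$ if $h(e)>0$ and $t\mapsto h(te-x)$ is real-rooted for every real $x$. The cone $\Gamma^h_+$ consists of those $x$ for which all these roots are nonnegative. A real polynomial is \emph{real stable} if it has no zero with all coordinates in the open upper half-plane $\HH$. Let $\C_+$ be the open right half-plane.

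\begin{definition}\label{def:pick}
A \emph{homogeneous Pick function} is a holomorphic map $G:\C_+^N\to\C_+$ that is real on $\R_{>0}^N$ and satisfies $G(\lambda s)=\lambda G(s)$ for all $\lambda>0$.
\end{definition}

Examples are the effective conductance of an electrical network, a Schur complement of $\sum_is_iA_i$ with $A_i\succeq0$, and the ratio $(h/D_vh)(\sum_is_iv_i)$ with $v,v_i$ in the cone of $h$. The network, the matrices and the degree of $h$ may be arbitrarily large. Our first result says that their size does not matter.

\begin{theorem}[Main Result I, informal statement of Theorem~\ref{thm:I}]\label{thm:Iinf}
Let $G$ be a homogeneous Pick function of $N$ variables, and let $\epsilon,\delta\in(0,1/2]$. There is a homogeneous real stable polynomial $H(s,t)=p(s)+t\,q(s)$ of degree $\poly(N,1/\epsilon,\log(1/\delta))$ such that
\[
e^{-\epsilon}G(s)\le \frac{p(s)}{q(s)}\le e^{\epsilon}G(s)\qquad\text{for all }s\in[\delta,1]^N.
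\]
\end{theorem}

For positive $s$, the inequality $z\le p(s)/q(s)$ says that $(s,-z)\in\Gamma^H_+$. So the constraint $z\le G(s)$ is approximated by a single hyperbolic constraint of low degree. Conversely, every such ratio $p/q$ is a homogeneous Pick function (Appendix~\ref{sec:examples}).

The degree is polynomial in $\log(1/\delta)$, so the approximation can hold over an exponentially wide range. That is enough to compress a sum of exponentially many terms while still seeing each of them.

\begin{theorem}[Main Result II, informal statement of Theorem~\ref{thm:II}]\label{thm:IIinf}
For every nonempty $X\subseteq\{0,1\}^n$ there is a hyperbolic polynomial $h$ in $n+1$ variables, of degree $\poly(n)$, whose feasible region $R=\{y:(y,1)\in\Gamma^h_+\}$ has two properties.
\begin{itemize}
\item $X\subseteq R\subseteq[0,1]^n$.
\item Every face of the cube that is disjoint from $X$ has $\ell_\infty$-distance at least $1/(16n|X|)$ from $R$.
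\end{itemize}
\end{theorem}

Nothing is assumed about $X$. Applied to the clauses satisfied by an assignment, the theorem gives the following.

\begin{corollary}[A relaxation that decides 3SAT]\label{cor:sat}
Max-3SAT on $n$ variables has a hyperbolic relaxation with $O(n^3)$ variables and degree $\poly(n)$. Its value is $1$ on every satisfiable formula, and at most $1-\Omega(2^{-n}n^{-6})$ on every unsatisfiable formula.
\end{corollary}

Thus Theorem~\ref{thm:lrs} fails for hyperbolic programs. The next corollary covers all minimization problems with nonnegative costs.

\begin{corollary}[Nonnegative costs]\label{cor:cost}
For $X$ and $R$ as in Theorem~\ref{thm:IIinf} and every $c\in\R_{\ge0}^n$,
\[
\frac{1}{16n^2|X|}\,\min_{x\in X}c\cdot x\ \le\ \min_{y\in R}c\cdot y\ \le\ \min_{x\in X}c\cdot x .
\]
\end{corollary}

For example, let $X$ be the set of Hamiltonian cycles of a complete graph. Then $R$ contains a point supported on a subgraph exactly when that subgraph is Hamiltonian. It also approximates the non-metric traveling salesman problem within a factor $2^{\poly(n)}$, a task that is NP-hard \cite{SG76}. The same construction counts solutions.

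\begin{corollary}[Counting]\label{cor:count}
Let $\mathcal A$ be a nonempty family of nonempty subsets of $[N]$, let $\epsilon\in(0,1/2]$, and put $Z(B)=|\{A\in\mathcal A:A\subseteq B\}|$. Let $s^B$ be the vector that is $1$ on $B$ and $\epsilon/(N|\mathcal A|)$ elsewhere. There is a homogeneous real stable $H$ of degree $\poly(N,1/\epsilon)$ such that, for all $B\subseteq[N]$,
\[
e^{-\epsilon}Z(B)\ \le\ \max\{z:(s^B,-z)\in\Gamma_+^H\}\ \le\ e^{\epsilon}(Z(B)+\epsilon).
\]
\end{corollary}

These results have two limits. First, the polynomials have exponentially many real coefficients, and we give no fast way to evaluate them. Second, the gap in Corollary~\ref{cor:sat} is exponentially small. We do not determine whether a hyperbolic relaxation of polynomial degree can have a constant gap.

\section{Related work}

\paragraph*{Approximation of Pick functions}
The closest precedent for Theorem~\ref{thm:Iinf} is Rudin's theorem that a bounded holomorphic function on the polydisc is a limit of rational inner functions \cite[Chapter 5]{Rud69}. His approximant is a dominant term plus its reflection, and our proof follows that idea. Rudin's approximants are not homogeneous, so they do not define convex cones. The class in Definition~\ref{def:pick} was studied by Bessmertny\u{\i} and by Kalyuzhny\u{\i}-Verbovetzki\u{\i} \cite{Kal04}, in connection with representations by Schur complements. For $N=2$ it reduces to functions of one variable, where approximation over an exponential range goes back to Zolotarev and Newman \cite{New64}. Fawzi, Saunderson and Parrilo \cite{FSP19} used one-variable rational approximation to build semidefinite programs.

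\paragraph*{Hyperbolic polynomials and determinants}
In three variables every hyperbolicity cone is a section of a positive semidefinite cone \cite{HV07}. The same holds in any number of variables for strictly hyperbolic polynomials \cite{KN26}. Amini and Br\"and\'en \cite{AB18} encoded an arbitrary uniform hypergraph in a stable polynomial. Raghavendra, Ryder, Srivastava and Weitz \cite{RRSW19} perturbed elementary symmetric polynomials to get cones that need exponentially large matrices. Both works show that a hyperbolic polynomial can store exponentially much information. Theorem~\ref{thm:IIinf} shows that this information can be used to cut off any collection of faces of the cube.

\paragraph*{Limits of convex relaxations}
Superpolynomial lower bounds for general linear formulations of the cut and traveling salesman polytopes were proved in \cite{FMP15}, and for semidefinite ones in \cite{LRS15}. The survey \cite{FGP22} discusses lifts to hyperbolicity cones. Saunderson \cite{Sau20} showed that long chains of faces obstruct lifts of low degree. Deciding which faces a set meets is a monotone problem, and linear programs for monotone functions were studied in \cite{OP19}. Our second result resembles Csirmaz's observation that every monotone access structure is realized by a polymatroid of small rank \cite{Csi97}.

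\paragraph*{Hyperbolic Kadison--Singer theorems}
The bounds of \cite{Bra18,ZZ23} do not depend on the degree of $h$. For matrices, the Kadison--Singer problem now has polynomial-time algorithms \cite{EJ26,Kat26}. Our proofs do not use these results.

\section{Proof Overview}

\subsection{Degree reduction}

A real stable polynomial $p+tq$ is the same thing as a ratio $p/q$ in which both $q$ and $p/q+t$ have no zeros on the product of upper half-planes. We use one denominator $q$ for all functions $G$. The numerator has the same shape as $q$, with coefficients weighted by samples of $G$.

\paragraph*{Smoothing in logarithmic coordinates.}
Put $s=e^u$. Then $\log G$ is $1$-Lipschitz in $u$ for the $\ell_\infty$ norm. We contract $u$ slightly toward the diagonal and convolve with a Gaussian. The result is an entire function $f(u)$ that is close to $G(e^u)$ on the box. Its imaginary part is bounded away from zero when the $s_i$ are real with mixed signs.

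\paragraph*{From a function to a theta series.}
For a small $\sigma$ we form two Laurent series with Gaussian coefficients,
\[
\Theta_0=\sum_{\sum_i\alpha_i=0}e^{-\sigma^2Q(\alpha)/2}s^\alpha,\qquad
\Theta_1\approx\sum_{\sum_i\alpha_i=1}e^{-\sigma^2Q(\alpha)/2}f(\sigma^2\alpha)\,s^\alpha ,
\]
where $Q$ is the squared distance to the diagonal. Sampling a function against a discrete Gaussian is Favard's approximation operator \cite{Fav44}. At a point $s=e^\xi$, the sums concentrate near $\alpha=\xi/\sigma^2$, up to a shift along the diagonal. This is the source of the logarithmic dependence on $\delta$.

\paragraph*{Applying Poisson summation.}
Poisson summation rewrites $\Theta_0$ and $\Theta_1$ as sums over the branches $u+2\pi\mathrm{i}m$ of the logarithm. At most points of $\HH^N$ one branch dominates, and there $\Theta_1/\Theta_0\approx f$. The exceptions lie near real points with mixed signs. There exactly two branches compete, and they are nearly complex conjugates. A direct computation shows that $\Im(\Theta_1/\Theta_0)$ stays positive.

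\paragraph*{From a series to a polynomial.}
Cutting off a series usually destroys stability. We multiply the coefficients by a wide binomial window instead. This operation is a limit of repeated differentiations, so it preserves stability, as in the theory of multiplier sequences \cite{PS14,BB09}. It barely changes the terms that matter on the box.

\subsection{Relaxations of sets in the cube}

Give each literal a conductance. For each $x\in X$, connect the $n$ literals that are true at $x$ in series, and put all these paths in parallel. The effective conductance of this network is a homogeneous Pick function. It is at least $1/n$ at each point of $X$. On a face that misses $X$, every path is broken. The network has exponential size, and Theorem~\ref{thm:Iinf} replaces it by a polynomial of degree $\poly(n,\log|X|)$.

\paragraph*{Roadmap.}
Appendix~\ref{sec:prelim} collects the facts we need. Appendix~\ref{sec:reduction} proves Theorem~\ref{thm:Iinf}. Appendix~\ref{sec:relax} proves Theorem~\ref{thm:IIinf} and the corollaries. Appendix~\ref{sec:examples} contains examples and open questions.

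\appendix

\section{Preliminaries}\label{sec:prelim}

\paragraph*{Notation.}
We write $\one$ for the all-ones vector and $\one_S$ for the indicator of $S\subseteq[N]$. For $x\in\C^N$, put
\[
\av{x}=\frac1N\sum_ix_i,\qquad Px=x-\av x\one,\qquad Q(x)=\sum_i(Px)_i^2=\frac1N\sum_{i<j}(x_i-x_j)^2 .
\]
The form $Q$ and the dot product involve no complex conjugation. For real $\theta$, put $\osc\theta=\max_i\theta_i-\min_i\theta_i$. Then $Q(\theta)\le N(\osc\theta)^2/4$.

Lipschitz constants refer to the $\ell_\infty$ norm. A function is \emph{$M$-tame} on a set if its modulus and its Lipschitz constant there are both at most $M$. The product of an $M$-tame and an $M'$-tame function is $2MM'$-tame.

\subsection{Real stable and hyperbolic polynomials}

\begin{fact}[{\cite{Gar59}, see also \cite{Ren06}}]\label{fac:garding}
Let $h$ be hyperbolic in direction $e$. The interior $\Gamma^h_{++}$ of $\Gamma^h_+$ is convex and is the connected component of $\{h\ne0\}$ containing $e$. The polynomial $h$ is hyperbolic in every direction in $\Gamma_{++}^h$, with the same cone.
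\end{fact}

Three consequences follow from the definitions. A homogeneous real stable polynomial with $h(\one)>0$ is hyperbolic in direction $\one$. A product of polynomials hyperbolic in direction $e$ is hyperbolic, and its cone is the intersection of their cones. If $\Lambda$ is linear and $\Lambda e'\in\Gamma^h_{++}$, then $h\circ\Lambda$ is hyperbolic in direction $e'$ with cone $\Lambda^{-1}(\Gamma^h_+)$.

\begin{fact}\label{fac:hypograph}
Let $H=p(s)+tq(s)$ be homogeneous and real stable, where $p,q$ are nonzero with nonnegative coefficients. For $s\in\R_{>0}^N$, we have $(s,-z)\in\Gamma^H_+$ if and only if $z\le p(s)/q(s)$. If the inequality is strict, then $(s,-z)\in\Gamma^H_{++}$.
\end{fact}
\begin{proof}
The set $\{(s,t):s>0,\ t>-p(s)/q(s)\}$ is connected, contains $\one$, and contains no zero of $H$. So it lies in $\Gamma_{++}^H$, and its closure lies in $\Gamma^H_+$. Conversely, $H\ge0$ on $\Gamma_+^H$ and $q(s)>0$.
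\end{proof}

\subsection{Homogeneous Pick functions}

\begin{lemma}[Logarithmic coordinates]\label{lem:log}
Let $G$ be a homogeneous Pick function. Then $g(u)=G(e^{u_1},\dots,e^{u_N})$ extends to a holomorphic function $g=e^\varphi$ on the tube $\{u:\osc(\Im u)<\pi\}$. Here $\varphi$ is real on $\R^N$ and $\varphi(u+c\one)=\varphi(u)+c$ for all $c\in\C$. For real $\xi$ and $\theta$ with $\osc\theta<\pi$:
\begin{enumerate}
\item[(i)] $\min_i\theta_i\le\Im\varphi(\xi+\mathrm i\theta)\le\max_i\theta_i$;
\item[(ii)] $\varphi$ is $1$-Lipschitz on $\R^N$;
\item[(iii)] if $\osc\theta\le(1-\beta)\pi$ with $0<\beta\le1$, then $\beta/2\le|g(\xi+\mathrm i\theta)|/g(\xi)\le2/\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
On the convex set $\{\|\Im u\|_\infty<\pi/2\}$, let $\varphi$ be the principal logarithm of $g$. Then $|\Im\varphi|<\pi/2$ there. The identity $\varphi(u+c\one)=\varphi(u)+c$ holds for real $c$. By analytic continuation it holds whenever both sides are defined, so it extends $\varphi$ to the tube.

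For every real $c$ with $\max\theta-\pi/2<c<\min\theta+\pi/2$ we get $|\Im\varphi(\xi+\mathrm i\theta)-c|<\pi/2$. Letting $c$ tend to the two endpoints proves (i). The derivative of $\varphi$ at $\xi$ in a real direction $w$ is $\lim_{y\downarrow0}\Im\varphi(\xi+\mathrm iyw)/y$. By (i) it has modulus at most $\|w\|_\infty$, which proves (ii).

For (iii), shift $\theta$ by a multiple of $\one$ so that $\vartheta=\|\theta\|_\infty\le(1-\beta)\pi/2$. We may assume $\vartheta>0$. The function
\[
\psi(z)=g\Big(\xi+\frac{\theta}{\vartheta}\log\frac{1+z}{1-z}\Big)
\]
maps the unit disc into $\C_+$. It has $\psi(0)=g(\xi)$ and $\psi(\mathrm ir)=g(\xi+\mathrm i\theta)$ for $r=\tan(\vartheta/2)$. By the Schwarz lemma, $|\psi(\mathrm ir)|/\psi(0)$ lies between $\frac{1-r}{1+r}$ and its reciprocal. Finally, $\frac{1-r}{1+r}=\tan(\frac\pi4-\frac\vartheta2)\ge\tan\frac{\beta\pi}4\ge\frac\beta2$.
\end{proof}

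\section{Degree Reduction}\label{sec:reduction}

This section proves the following theorem.

\begin{theorem}[Formal statement of Theorem~\ref{thm:Iinf}]\label{thm:I}
There is an absolute constant $T_0$ with the following property. Let $G$ be a homogeneous Pick function of $N$ variables, let $\epsilon,\delta\in(0,1/2]$, and let $T$ be an integer with
\[
T\ge\max\{T_0,\ N,\ 1/\epsilon,\ \ln(1/\delta)\}.
\]
Then there are nonzero homogeneous polynomials $p,q$ with nonnegative coefficients and $\deg q+1=\deg p\le T^{60}$, such that $p(s)+tq(s)$ is real stable and
\[
e^{-\epsilon}G(s)\le p(s)/q(s)\le e^{\epsilon}G(s)\qquad\text{for all }s\in[\delta,1]^N.
\]
\end{theorem}

Section~\ref{sec:smooth} smooths $G$. Section~\ref{sec:theta} defines the two theta series, and Section~\ref{sec:stable} proves that they form a stable pair. Section~\ref{sec:trunc} shows how to truncate them. Section~\ref{sec:combine} finishes the proof.

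If $N=1$ then $G$ is linear and there is nothing to prove, so assume $N\ge2$. We use the parameters
\[
\gamma=\tau=T^{-3},\qquad\sigma=T^{-13},\qquad\rho_0=T^{-16},\qquad L=T^{58}.
\]
Inequalities between explicit functions of $T$ are asserted for $T\ge T_0$.

\subsection{Smoothing the function}\label{sec:smooth}

Let $g$ be as in Lemma~\ref{lem:log}, and define
\[
g_\gamma(u)=g\big((1-\gamma)u+\gamma\av u\one\big).
\]
This is holomorphic for $\osc(\Im u)<\pi/(1-\gamma)$. It satisfies $g_\gamma(u+c\one)=e^cg_\gamma(u)$, and $\log g_\gamma$ is $1$-Lipschitz on $\R^N$.

Let $V=\{x\in\R^N:\av x=0\}$, and let $Z$ be a standard Gaussian vector in $V$. For $v>0$ define the entire function
\begin{equation}\label{eq:fv}
f_v(u)=\frac{e^{\av u}}{(2\pi v)^{(N-1)/2}}\int_Vg_\gamma(x)\,e^{-Q(u-x)/(2v)}\,dx .
\end{equation}
It satisfies $f_v(u+c\one)=e^cf_v(u)$. For real $u$ we have
\begin{equation}\label{eq:avg}
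f_v(u)=\E\,g_\gamma(u+\sqrt v\,Z).
\end{equation}
By Lemma~\ref{lem:log}(ii) and (iii), the right side is holomorphic on the domain of $g_\gamma$. So \eqref{eq:avg} holds on that whole domain. Put $f=f_{\tau^2}$.

\begin{lemma}[The smoothed function on real points]\label{lem:real}
The function $\log f$ is $1$-Lipschitz on $\R^N$, and $|\log f(\xi)-\log g(\xi)|\le2T^{-2}$ for $\xi\in[-T,0]^N$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{eq:avg}. For the second, $|\log g_\gamma(\xi)-\log g(\xi)|\le\gamma\|P\xi\|_\infty\le T^{-2}$. Also $f(\xi)/g_\gamma(\xi)$ lies between $\E e^{-\tau\|Z\|_2}$ and $\E e^{\tau\|Z\|_2}$. We have
\[
\E e^{\tau\|Z\|_2}\le\E e^{\tau(1+\|Z\|_2^2)/2}=e^{\tau/2}(1-\tau)^{-(N-1)/2}\le e^{\tau N}\le e^{T^{-2}},
\]
and $\E e^{-\tau\|Z\|_2}\ge1/\E e^{\tau\|Z\|_2}$ by Jensen's inequality.
\end{proof}

\begin{lemma}[The smoothed function on complex points]\label{lem:complex}
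Fix $\xi\in\R^N$, and put $F(\theta)=f(\xi+\mathrm i\theta)/f(\xi)$ for $\theta\in\R^N$.
\begin{enumerate}
\item[(a)] $F(-\theta)=\overline{F(\theta)}$ and $F(\theta+2\pi\one)=F(\theta)$.
\item[(b)] For $\theta\in[0,\pi]^N$ we have $\Im F(\theta)\ge T^{-8}\Delta(\theta)$, where $\Delta(\theta)=\min\{\|\theta\|_\infty,\|\pi\one-\theta\|_\infty\}$.
\item[(c)] $F$ is $T^7$-tame on $\{\osc\theta\le\pi+\gamma\}$.
\item[(d)] For $r\ge1$, $F$ is $\exp(T^8r^2)$-tame on $\{\osc\theta\le3\pi r\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds because $f$ is real on $\R^N$ and $f(u+c\one)=e^cf(u)$.

By \eqref{eq:avg}, on the sets in (b) and (c), $F$ is an average of the functions $\theta\mapsto g_\gamma(\xi'+\mathrm i\theta)/g_\gamma(\xi')$ with $\xi'\in\R^N$. The averaging measure does not depend on $\theta$. So it suffices to prove (b) and (c) for these functions.

For (b), put $\theta'=(1-\gamma)\theta+\gamma\av\theta\one$. Then $\osc\theta'\le(1-\gamma)\pi$, so the modulus is at least $\gamma/2$ by Lemma~\ref{lem:log}(iii). Both $\av\theta$ and $\pi-\av\theta$ are at least $\Delta/N$. Hence all coordinates of $\theta'$ lie in $[\gamma\Delta/N,\ \pi-\gamma\Delta/N]$. By Lemma~\ref{lem:log}(i), so does the argument. The imaginary part is therefore at least $\frac\gamma2\cdot\frac2\pi\cdot\frac{\gamma\Delta}N\ge T^{-8}\Delta$.

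For (c), note that $(1-\gamma)(\pi+2\gamma)\le(1-\gamma/3)\pi$. So Lemma~\ref{lem:log}(iii) gives
\[
|g_\gamma(u)|\le(6/\gamma)\,g_\gamma(\Re u)\qquad\text{if }\osc(\Im u)\le\pi+2\gamma .
\]
Let $w$ be real with $\|w\|_\infty=1$. Apply Cauchy's estimate to $z\mapsto g_\gamma(\xi'+\mathrm i\theta+zw)$ on the disc $|z|\le\gamma/2$. The derivative at $0$ has modulus at most $24\gamma^{-2}g_\gamma(\xi')\le T^7g_\gamma(\xi')$. The set in (c) is convex, so (c) follows.

For (d), formula \eqref{eq:fv} gives
\begin{equation}\label{eq:growth}
|f(u)|\le f(\Re u)\,e^{Q(\Im u)/(2\tau^2)} .
\end{equation}
Take $u=\xi+\mathrm i\theta+zw$ with $|z|\le1$. Then $\osc(\Im u)\le3\pi r+2\le12r$, so
\[
|f(u)|\le e\,f(\xi)\exp(18Nr^2T^6)\le f(\xi)\exp(T^8r^2).
\]
Cauchy's estimate on the unit disc gives the same bound for the derivative.
\end{proof}

\subsection{Defining the theta series}\label{sec:theta}

With $\alpha$ ranging over $\Z^N$, define
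\begin{align*}
\Theta_0(u)&=\sum_{\alpha_1+\dots+\alpha_N=0}e^{-\sigma^2Q(\alpha)/2}\,e^{\alpha\cdot u},\\
\Theta_1(u)&=\sum_{\alpha_1+\dots+\alpha_N=1}e^{-\sigma^2Q(\alpha)/2}\,f_{\tau^2-\sigma^2}(\sigma^2P\alpha)\,e^{\alpha\cdot u}.
\end{align*}
The coefficients are positive. They decay like a Gaussian, because $Q(\alpha)\ge\|\alpha\|_2^2-1$ and $f_{\tau^2-\sigma^2}$ grows at most exponentially on $\R^N$. So $\Theta_0$ and $\Theta_1$ are Laurent series in $s=e^u$ that converge on $(\C\setminus\{0\})^N$. They are homogeneous of degrees $0$ and $1$.

\begin{lemma}[Sum over branches]\label{lem:poisson}
Let $W(u)=e^{Q(u)/(2\sigma^2)}$. There is a constant $c>0$ such that, for all $u\in\C^N$,
\[
\Theta_0(u)=c\sum_mW(u+2\pi\mathrm im),\qquad\Theta_1(u)=c\sum_mW(u+2\pi\mathrm im)\,f(u+2\pi\mathrm im).
\]
Here $m$ ranges over $\Z^N/\Z\one$.
\end{lemma}
\begin{proof}
For $x\in V$, put $\psi_u(x)=e^{-\sigma^2Q(x)/2+x\cdot u}f_{\tau^2-\sigma^2}(\sigma^2x)$. This is a Schwartz function on $V$, since all derivatives of $f_{\tau^2-\sigma^2}$ grow at most exponentially. For real $u$, completing the square and using \eqref{eq:avg} gives
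\[
\int_V\psi_u(x)\,dx=c'\,W(u)\,\E f_{\tau^2-\sigma^2}(Pu+\sigma Z)=c'\,W(u)f(Pu),
\]
where $c'=(2\pi/\sigma^2)^{(N-1)/2}$. The two outer expressions are entire in $u$, so they agree for all $u\in\C^N$.

The lattice $\mathcal L=\Z^N\cap V$ has dual lattice $P\Z^N\cong\Z^N/\Z\one$. Let $x_0=P\one_{\{1\}}$. If $\sum_i\alpha_i=1$, then $\alpha\cdot u=P\alpha\cdot u+\av u$, and $P\alpha$ ranges over $x_0+\mathcal L$. Poisson summation gives
\[
\Theta_1(u)=e^{\av u}\sum_{x\in x_0+\mathcal L}\psi_u(x)=\frac{e^{\av u}}{\operatorname{covol}\mathcal L}\sum_me^{-2\pi\mathrm i\,m\cdot x_0}\int_V\psi_{u+2\pi\mathrm im}(x)\,dx .
\]
Since $m\cdot x_0=m_1-\av m$, we have $e^{\av u}e^{-2\pi\mathrm i\,m\cdot x_0}=e^{\av{u+2\pi\mathrm im}}$. Now use $e^{\av{u'}}f(Pu')=f(u')$. This proves the formula for $\Theta_1$ with $c=c'/\operatorname{covol}\mathcal L$. The formula for $\Theta_0$ is the same computation with $x_0=0$, without the factors $f$ and $e^{\av u}$.
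\end{proof}

\subsection{Applying the sum over branches to prove stability}\label{sec:stable}

This subsection proves the central lemma.

\begin{lemma}\label{lem:stable}
Let $\xi\in\R^N$.
\begin{enumerate}
\item[(i)] For $\theta\in(0,\pi)^N$ we have $\Im\big(\Theta_1(\xi+\mathrm i\theta)\,\overline{\Theta_0(\xi+\mathrm i\theta)}\big)>0$.
\item[(ii)] Both $\Theta_0(\xi)/(cW(\xi))$ and $\Theta_1(\xi)/(cW(\xi)f(\xi))$ are within $e^{-T}$ of $1$.
\end{enumerate}
\end{lemma}

Fix $\xi$, and let $F$ be as in Lemma~\ref{lem:complex}. For $\theta\in[0,\pi]^N$ and a class $m$, put
\[
D_m(\theta)=Q(\theta+2\pi m)-Q(\theta),\qquad\omega_m(\theta)=e^{-D_m(\theta)/(2\sigma^2)},\qquad\chi_m=e^{2\pi\mathrm i\,P\xi\cdot m/\sigma^2}.
\]
The number $\chi_m$ has modulus $1$ and does not depend on $\theta$. Lemma~\ref{lem:poisson} reads
\[
\Theta_0(\xi+\mathrm i\theta)=cW(\xi+\mathrm i\theta)\,A(\theta),\qquad\Theta_1(\xi+\mathrm i\theta)=cW(\xi+\mathrm i\theta)f(\xi)\,B(\theta),
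\]
where
\[
A(\theta)=\sum_m\chi_m\omega_m(\theta),\qquad B(\theta)=\sum_m\chi_m\omega_m(\theta)F(\theta+2\pi m).
\]
Part (i) says that $E(\theta)=\Im(B(\theta)\overline{A(\theta)})$ is positive on $(0,\pi)^N$.

We first identify the branches that matter. A nonzero class either has $\osc m\ge2$, or it equals $-\one_S$ for a unique $S$ with $\emptyset\ne S\ne[N]$.

\begin{claim}[Gaps between branches]\label{clm:gap}
Let $\theta\in[0,\pi]^N$. If $r=\osc m\ge2$, then $D_m(\theta)\ge\frac{4\pi}N\rho_0r^2$. If $\emptyset\ne S\ne[N]$, then $D_{-\one_S}(\theta)\ge\frac{4\pi}N\|\theta-\pi\one_S\|_\infty$, with equality at $\theta=\pi\one_S$.
\end{claim}
\begin{proof}
With $k_{ij}=m_i-m_j$, we have
\[
D_m(\theta)=\frac{4\pi}N\sum_{i<j}k_{ij}\,(\pi k_{ij}+\theta_i-\theta_j).
\]
Since $|\theta_i-\theta_j|\le\pi$, each summand is at least $\pi|k_{ij}|(|k_{ij}|-1)\ge0$. A pair with $|k_{ij}|=r\ge2$ contributes at least $\pi r(r-1)\ge\rho_0r^2$.

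For $m=-\one_S$, the sum equals $\sum_{i\in S,\,j\notin S}\big((\pi-\theta_i)+\theta_j\big)$. Its terms are nonnegative, and every coordinate of $\theta-\pi\one_S$ appears in it in absolute value.
\end{proof}

\begin{claim}[The remaining branches are negligible]\label{clm:tail}
Let $U\subseteq[0,\pi]^N$ be convex. Let $\mathcal M$ be a set of nonzero classes such that $D_m\ge\frac{4\pi}N\rho_0(\osc m)^2$ on $U$ for all $m\in\mathcal M$. Then the total contributions of $\mathcal M$ to $A$ and to $B$ are both $e^{-T}$-tame on $U$.
\end{claim}
\begin{proof}
Let $m\in\mathcal M$ and $r=\osc m$. On $U$ we have $\omega_m\le\exp(-2\pi\rho_0r^2/(N\sigma^2))\le\exp(-2\pi T^9r^2)$. The function $D_m$ is affine in $\theta$, with Lipschitz constant $4\pi\|Pm\|_1\le4\pi Nr$. So $\omega_m$ is $T^{28}r\exp(-2\pi T^9r^2)$-tame on $U$.

Since $\osc(\theta+2\pi m)\le3\pi r$, Lemma~\ref{lem:complex}(d) shows that $F(\theta+2\pi m)$ is $\exp(T^8r^2)$-tame. Hence the terms of $m$ in $A$ and in $B$ are $\exp(-T^9r^2)$-tame. At most $(r+1)^N\le e^{Tr}$ classes have oscillation $r$, and $\sum_{r\ge1}e^{Tr-T^9r^2}\le e^{-T}$.
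\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
At $\theta=0$, Claim~\ref{clm:gap} shows that all nonzero classes satisfy the hypothesis of Claim~\ref{clm:tail}. Since $F(0)=1$, this proves (ii). For (i), let $\theta\in(0,\pi)^N$.

\medskip\noindent\emph{Case 1: $\|\theta-\pi\one_S\|_\infty\ge\rho_0$ for all $S\subseteq[N]$.}
Claim~\ref{clm:tail} applies to $U=\{\theta\}$ and all nonzero classes. So $|A-1|\le e^{-T}$ and $|B-F(\theta)|\le e^{-T}$. Also $\Delta(\theta)\ge\rho_0$. By Lemma~\ref{lem:complex}(b) and (c),
\[
E(\theta)\ge T^{-8}\rho_0-(T^7+2)e^{-T}>0 .
\]

\medskip\noindent\emph{Case 2: $\rho=\|\theta-\pi\one_S\|_\infty<\rho_0$ for some $S\subseteq[N]$.}
Here $\rho>0$. Let $U$ be the set of points of $[0,\pi]^N$ within distance $\rho_0$ of the vertex $\pi\one_S$. Let $A_*$ and $B_*$ be the parts of $A$ and $B$ that come from the classes $0$ and $-\one_S$. These are the same class if $S=\emptyset$ or $S=[N]$, and then we count it once. Put $E_*=\Im(B_*\overline{A_*})$.

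By Claims~\ref{clm:gap} and~\ref{clm:tail}, $A-A_*$ and $B-B_*$ are $e^{-T}$-tame on $U$. On $U$ we also have $\omega_{-\one_S}\le1$, so $\omega_{-\one_S}$ is $T^{28}$-tame. Moreover, $\osc(\theta'-2\pi\one_S)\le\pi+2\rho_0\le\pi+\gamma$ for $\theta'\in U$. By Lemma~\ref{lem:complex}(c), $A$ and $B_*$ are then $T^{36}$-tame on $U$. It follows that
\[
E-E_*=\Im\big((B-B_*)\overline A+B_*\overline{(A-A_*)}\big)
\]
is $T^{-9}$-tame on $U$.

At the vertex $\pi\one_S$, the point $s=e^{\xi+\mathrm i\pi\one_S}$ is real. So $\Theta_0$ and $\Theta_1$ are real there, and $E(\pi\one_S)=0$. We show below that
\begin{equation}\label{eq:main}
E_*(\pi\one_S)=0\qquad\text{and}\qquad E_*(\theta)\ge T^{-8}\rho .
\end{equation}
Given \eqref{eq:main}, the Lipschitz bound yields $E(\theta)\ge(T^{-8}-T^{-9})\rho>0$, as required.

If $S=\emptyset$ or $S=[N]$, then $E_*=\Im F$, $F(\pi\one_S)=\pm1$ and $\Delta(\theta)=\rho$. So \eqref{eq:main} follows from Lemma~\ref{lem:complex}(b).

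Otherwise, write $\omega=\omega_{-\one_S}(\theta)$, $\chi=\chi_{-\one_S}$ and $F_*=F(\pi\one_S)$. Then $F(-\pi\one_S)=\overline{F_*}$. By Lemma~\ref{lem:complex}(c),
\[
A_*=1+\chi\omega,\qquad\big|B_*-(F_*+\chi\omega\overline{F_*})\big|\le2T^7\rho .
\]
In the product $(F_*+\chi\omega\overline{F_*})(1+\overline\chi\omega)$, the two cross terms are complex conjugates. Its imaginary part is therefore $(1-\omega^2)\Im F_*$, and
\begin{equation}\label{eq:two}
\big|E_*(\theta)-(1-\omega^2)\Im F_*\big|\le4T^7\rho .
\end{equation}
The same computation applies at the vertex, where $\rho=0$ and $\omega=1$. This gives $E_*(\pi\one_S)=0$.

By Lemma~\ref{lem:complex}(b), $\Im F_*\ge\pi T^{-8}$. By Claim~\ref{clm:gap} and concavity of $1-e^{-x}$,
\[
1-\omega^2\ge1-e^{-4\pi T^{25}\rho}\ge\frac{\rho}{\rho_0}\big(1-e^{-4\pi T^9}\big)\ge\frac{T^{16}\rho}{2}.
\]
So \eqref{eq:two} gives $E_*(\theta)\ge(\frac\pi2T^8-4T^7)\rho\ge T^{-8}\rho$. This proves \eqref{eq:main}.
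\end{proof}

\subsection{From a Laurent series to a polynomial}\label{sec:trunc}

For an integer $n\ge1$, define the binomial window
\[
\lambda_n(k)=\frac{(n!)^2}{(n+k)!\,(n-k)!}\quad\text{for }|k|\le n,\qquad\lambda_n(k)=0\quad\text{otherwise}.
\]
For $|k|\le n$ we have $\lambda_n(k)=\prod_{j=1}^{|k|}\big(1-\frac{2j-1}{n+j}\big)$. Hence, for all $k\in\Z$,
\begin{equation}\label{eq:window}
\max\{0,\,1-k^2/n\}\le\lambda_n(k)\le1 .
\end{equation}
Let $\mathcal S_d$ be the set of complex polynomials of degree at most $d$ that are zero or have no zeros in $\HH$. It is closed, by Hurwitz's theorem.

\begin{claim}\label{clm:hadamard}
Let $\phi(z)=\sum_{k\in\Z}c_kz^k$ have no zeros in $\HH$, and suppose $|c_k|\le Ce^{-bk^2}$ for some $C,b>0$. Then $\phi$ is a locally uniform limit on $\C\setminus\{0\}$ of functions $z^{-n}p_n(z)$, with $p_n\in\mathcal S_{2n}$ and $n\to\infty$ along a subsequence.
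\end{claim}
\begin{proof}
This is Hadamard's factorization on the punctured plane. On $|z|=e^r$ we have $\log|\phi|\le O(1+r^2)$. By Jensen's formula, the mean of $\log|\phi|$ on this circle is convex in $r$, and the increments of its slope count zeros. So $\phi$ has $O(1+r)$ zeros $z_j$ with $|\ln|z_j||\le r$. The product
\[
Y(z)=\prod_{|z_j|\ge1}(1-z/z_j)\prod_{|z_j|<1}(1-z_j/z)
\]
therefore converges, and $\log|Y|\le O(1+r^2)$ on $|z|=e^r$.

The quotient $\phi/Y$ has no zeros, so it equals $z^\ell e^{\psi(z)}$ for an integer $\ell$ and a Laurent series $\psi=\sum_k\psi_kz^k$. The circle means of $\log|\phi|$ and $\log|Y|$ are convex in $r$, hence bounded below by affine functions. Together with the upper bounds, this shows that the mean of $|\Re\psi|$ on $|z|=e^r$ is $O(1+r^2)$. The $k$-th Fourier coefficient of $\Re\psi$ on that circle is $(\psi_ke^{kr}+\overline{\psi_{-k}}e^{-kr})/2$. Letting $r\to\pm\infty$ shows that $\psi_k=0$ for $k\ne0$.

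So $\phi=e^{\psi_0}z^\ell Y$. The partial products are Laurent polynomials without zeros in $\HH$, and each can be written as $z^{-n}p_n(z)$ with $n$ as large as we like.
\end{proof}

\begin{lemma}[The window preserves stability]\label{lem:trunc}
Let $\Omega\subseteq\C^d$ be open and connected, and let $c_k$, $k\in\Z$, be holomorphic on $\Omega$. Suppose that:
\begin{itemize}
\item for each $y\in\Omega$ there are $C,b>0$ with $|c_k(y)|\le Ce^{-bk^2}$ for all $k$;
\item the set $I=\{k:c_k\not\equiv0\}$ is an interval of integers containing $0$;
\item $\sum_kc_k(y)z^k$ has no zeros in $\HH\times\Omega$.
\end{itemize}
Then $\sum_k\lambda_L(k)c_k(y)z^k$ has no zeros in $\HH\times\Omega$.
\end{lemma}
\begin{proof}
Fix $y$, and take $p_n(z)=\sum_{|k|\le n}c_k^{(n)}z^{n+k}$ from Claim~\ref{clm:hadamard}. Then $c_k^{(n)}\to c_k(y)$ for each $k$.

By the Gauss--Lucas theorem, differentiation maps $\mathcal S_j$ to $\mathcal S_{j-1}$. The map $p\mapsto z^jp(-1/z)$ preserves $\mathcal S_j$. Composing these maps shows that $z^a\mapsto(j-a)z^a$ also sends $\mathcal S_j$ to $\mathcal S_{j-1}$. For $n\ge L$, apply this last operation to $p_n$ for $j=2n,2n-1,\dots,n+L+1$, and then differentiate $n-L$ times. Up to a positive constant, the result is
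\[
\sum_{|k|\le L}\frac{\lambda_L(k)}{\lambda_n(k)}\,c_k^{(n)}z^{L+k}\in\mathcal S_{2L}.
\]
Let $n\to\infty$. By \eqref{eq:window}, $\sum_k\lambda_L(k)c_k(y)z^{L+k}\in\mathcal S_{2L}$. It remains to show that this polynomial is nonzero. We show that $c_0$ has no zeros in $\Omega$.

Suppose $c_k(y)\ne0$. For large $n$, the $(n+k)$-th derivative of $p_n$ is nonzero at $0$, and its zeros $w_j$ satisfy $\Im w_j\le0$. Its logarithmic derivative at $0$ is $\sum_j(-1/w_j)$, which has nonpositive imaginary part. In the limit,
\begin{equation}\label{eq:ratio}
\Im\big(c_{k+1}(y)/c_k(y)\big)\le0\qquad\text{whenever }c_k(y)\ne0 .
\end{equation}

Now suppose that $k\in I$, $c_k(y_0)=0$ and $c_{k'}(y_0)\ne0$ for some $k'=k\pm1$. Then $c_k/c_{k'}$ is holomorphic and nonconstant near $y_0$, and it vanishes at $y_0$. By the open mapping theorem it takes values in both open half-planes. This contradicts \eqref{eq:ratio}.

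So if $c_0(y_0)=0$, then $c_k(y_0)=0$ for all $k\in I$, by induction on $|k|$. The series would then vanish on $\HH\times\{y_0\}$, contrary to the hypothesis.
\end{proof}

\subsection{Combining together: proof of Theorem~\ref{thm:I}}\label{sec:combine}

\begin{proof}[Proof of Theorem~\ref{thm:I}]
Write $\Theta_j=\sum_\alpha\kappa_{j,\alpha}s^\alpha$ for $j=0,1$. Put $\Lambda(\alpha)=\prod_i\lambda_L(\alpha_i)$, and define
\[
q(s)=\sum_\alpha\Lambda(\alpha)\,\kappa_{0,\alpha}\,s^{\alpha+L\one},\qquad p(s)=\sum_\alpha\Lambda(\alpha)\,\kappa_{1,\alpha}\,s^{\alpha+L\one}.
\]
These are nonzero homogeneous polynomials with nonnegative coefficients. Their degrees are $NL$ and $NL+1\le T^{60}$.

\medskip\noindent\emph{Stability.}
By Lemma~\ref{lem:stable}(i), $\Theta_0\ne0$ and $\Im(\Theta_1/\Theta_0)>0$ for $s\in\HH^N$. So $\Theta_1+t\Theta_0$ has no zeros in $\HH^{N+1}$.

Apply Lemma~\ref{lem:trunc} to the variables $s_1,\dots,s_N$ in turn. At step $i$, the parameter $y$ consists of $t$ and the $s_j$ with $j\ne i$, and $\Omega=\HH^N$. The decay hypothesis follows from the Gaussian decay of the $\kappa_{j,\alpha}$. The set $I$ is $\Z$ if $i<N$, and it is $[-(N-1)L,\,(N-1)L+1]\cap\Z$ if $i=N$. After the last step, multiply by $s^{L\one}$. We conclude that $p+tq$ has no zeros in $\HH^{N+1}$.

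\medskip\noindent\emph{Approximation.}
Let $s=e^\xi\in[\delta,1]^N$, so $\xi\in[-T,0]^N$. Fix $j\in\{0,1\}$, and draw $\alpha$ with probability $\kappa_{j,\alpha}s^\alpha/\Theta_j(\xi)$. Let $\eta=\pm T^{-27}\one_{\{i\}}$. Then
\[
\log\frac{W(\xi+\eta)}{W(\xi)}=\frac{P\xi\cdot\eta+Q(\eta)/2}{\sigma^2}\le1+T^{-28}.
\]
By Lemmas~\ref{lem:real} and~\ref{lem:stable}(ii), $\E e^{\alpha\cdot\eta}=\Theta_j(\xi+\eta)/\Theta_j(\xi)\le3$. Averaging over the sign of $\eta$ gives $\E\cosh(T^{-27}\alpha_i)\le3$, so $\E\alpha_i^2\le4T^{54}$. By \eqref{eq:window},
\[
1\ge\E\Lambda(\alpha)\ge1-\frac{\E\|\alpha\|_2^2}{L}\ge1-4T^{-3}\ge1-T^{-2}.
\]
Thus $\log(p/q)$ and $\log(\Theta_1/\Theta_0)$ differ by at most $2T^{-2}$ at $s$. By Lemma~\ref{lem:stable}(ii), the latter is within $3e^{-T}$ of $\log f(\xi)$. By Lemma~\ref{lem:real}, this is within $2T^{-2}$ of $\log G(s)$. The total error is at most $5T^{-2}\le\epsilon$.
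\end{proof}

\section{Hyperbolic Relaxations of Sets in the Cube}\label{sec:relax}

This section proves the following theorem and its corollaries.

\begin{theorem}[Formal statement of Theorem~\ref{thm:IIinf}]\label{thm:II}
Let $X\subseteq\{0,1\}^n$ be nonempty, and put $\eta=1/(16n|X|)$. There is a hyperbolic polynomial $h\in\R[y_1,\dots,y_n,y_0]$ of degree $O(n^{60})$ such that $R=\{y:(y,1)\in\Gamma_+^h\}$ satisfies:
\begin{enumerate}
\item[(i)] $X\subseteq R\subseteq[0,1]^n$;
\item[(ii)] if $\Phi$ is a face of $[0,1]^n$ with $\Phi\cap X=\emptyset$, then $\|y-y'\|_\infty>\eta$ for all $y\in R$ and $y'\in\Phi$.
\end{enumerate}
\end{theorem}

\subsection{Defining the network}

Use $N=2n$ variables $s_{i,b}$, with $i\in[n]$ and $b\in\{0,1\}$, and define
\[
G(s)=\sum_{x\in X}\Big(\sum_{i=1}^n\frac1{s_{i,x_i}}\Big)^{-1}.
\]
The half-plane $\C_+$ is closed under sums and reciprocals, so $G$ is a homogeneous Pick function. Define a linear map $s(y,y_0)$ by
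\[
s_{i,1}=\eta y_0+(1-\eta)y_i,\qquad s_{i,0}=\eta y_0+(1-\eta)(y_0-y_i).
\]
For $y\in[0,1]^n$ we have $s(y,1)\in[\eta,1]^N$.

\begin{claim}\label{clm:network}
If $y\in X$, then $G(s(y,1))\ge1/n$. If $y\in[0,1]^n$ is within $\ell_\infty$-distance $\eta$ of a face $\Phi$ disjoint from $X$, then $G(s(y,1))\le1/(8n)$.
\end{claim}
\begin{proof}
If $y\in X$, the term $x=y$ equals $1/n$. For the second statement, let $x\in X$. Since $x\notin\Phi$, some coordinate $i$ is fixed on $\Phi$ to the value $1-x_i$. Then $s_{i,x_i}\le2\eta$, so the term of $x$ is at most $2\eta$. The sum is at most $2\eta|X|=1/(8n)$.
\end{proof}

\subsection{Combining together: proof of Theorem~\ref{thm:II}}

\begin{proof}[Proof of Theorem~\ref{thm:II}]
Apply Theorem~\ref{thm:I} to $G$ with $\epsilon=1/2$ and $\delta=\eta$. Since $|X|\le2^n$, we may take $T=O(n)$. Let $H=p+tq$ be the resulting polynomial, and put $\tilde G(y)=(p/q)(s(y,1))$ for $y\in[0,1]^n$. By Claim~\ref{clm:network}, $\tilde G\ge1/(2n)$ on $X$. Also $\tilde G\le1/(4n)$ within distance $\eta$ of any face disjoint from $X$. Define
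\[
h(y,y_0)=H\Big(s(y,y_0),-\frac{y_0}{3n}\Big)\prod_{i=1}^ny_i(y_0-y_i).
\]
By continuity, there is $y^*\in(0,1)^n$ near a point of $X$ with $\tilde G(y^*)>1/(3n)$. By Facts~\ref{fac:garding} and~\ref{fac:hypograph}, every factor of $h$ is hyperbolic in direction $(y^*,1)$. So $h$ is hyperbolic in that direction, and
\[
R=\{y\in[0,1]^n:\tilde G(y)\ge1/(3n)\}.
\]
Both (i) and (ii) follow.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:sat}]
Let $M=O(n^3)$ be the number of clauses with at most three literals. Map each assignment to the vector in $\{0,1\}^M$ that records which clauses it satisfies. Let $X$ be the image, so $|X|\le2^n$, and let $R$ be given by Theorem~\ref{thm:II}. For a formula with clause set $J$, the relaxation maximizes $|J|^{-1}\sum_{j\in J}y_j$ over $R$.

If the formula is satisfiable, the value is $1$, by (i). Otherwise the face $\{y:y_j=1\text{ for all }j\in J\}$ is disjoint from $X$. By (ii), every $y\in R$ has $y_j<1-\eta$ for some $j\in J$. The value is then at most $1-\eta/M\le1-2^{-n}/(16M^2)$.
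\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cost}]
The upper bound holds because $X\subseteq R$. Let $\beta=\min_{x\in X}\max_ic_ix_i$, so that $\min_{x\in X}c\cdot x\le n\beta$. If $\beta=0$, the lower bound is clear. Otherwise the face $\{y:y_i=0\text{ whenever }c_i\ge\beta\}$ is disjoint from $X$. So every $y\in R$ has $y_i>\eta$ for some $i$ with $c_i\ge\beta$, and $c\cdot y\ge\eta\beta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Let $\delta=\epsilon/(N|\mathcal A|)$ and
\[
G(s)=\sum_{A\in\mathcal A}|A|\Big(\sum_{i\in A}\frac1{s_i}\Big)^{-1}.
\]
At $s^B$, the term of $A$ equals $1$ if $A\subseteq B$, and it lies in $[0,N\delta]$ otherwise. So $Z(B)\le G(s^B)\le Z(B)+\epsilon$. Apply Theorem~\ref{thm:I}, noting that $\ln(1/\delta)\le N+\ln(N/\epsilon)$. By Fact~\ref{fac:hypograph}, the maximum in the statement equals $p(s^B)/q(s^B)$.
\end{proof}

\section{Examples and Discussion}\label{sec:examples}

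\paragraph*{Examples of homogeneous Pick functions}
\begin{itemize}
\item \emph{Series and parallel connections.} The coordinates $s_i$ belong to the class. If $G_1$ and $G_2$ do, so do $G_1+G_2$ and $(G_1^{-1}+G_2^{-1})^{-1}$.

\item \emph{Schur complements.} Let $A_1,\dots,A_N$ be real positive semidefinite matrices of any size with positive definite sum, and let $v\ne0$ be real. For $s\in\C_+^N$, the matrix $\sum_is_iA_i$ has positive definite Hermitian part, and so does its inverse. Hence $G(s)=\big(v^\top(\sum_is_iA_i)^{-1}v\big)^{-1}$ belongs to the class.

\item \emph{Barrier ratios.} Let $h$ be hyperbolic of any positive degree, and let $v,v_1,\dots,v_N\in\Gamma_{++}^h$. By Fact~\ref{fac:garding}, $h$ has no complex zero whose real part lies in $\Gamma^h_{++}$. So for $s\in\C_+^N$, the zeros of $t\mapsto h(\sum_is_iv_i+tv)$ lie in the open left half-plane. Its logarithmic derivative at $t=0$ therefore lies in $\C_+$. Hence $G(s)=(h/D_vh)(\sum_is_iv_i)$ belongs to the class.

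\item \emph{The approximants themselves.} Let $p+tq$ be as in Fact~\ref{fac:hypograph}. By homogeneity it has no zeros in $\C_+^{N+1}$. By Hurwitz's theorem $q$ has none in $\C_+^N$, so $\Re(p/q)\ge0$ there. The ratio is nonconstant, so the inequality is strict, and $p/q$ belongs to the class.
\end{itemize}

\paragraph*{Open questions}
\begin{itemize}
\item \emph{The gap.} Can the distance $1/(16n|X|)$ in Theorem~\ref{thm:II} be improved to $1/\poly(n)$? By Theorem~\ref{thm:I}, it would suffice to find a homogeneous Pick function that separates the two cases of Claim~\ref{clm:network} with that value of $\eta$. No control on its degree is needed. We also do not know whether hyperbolic relaxations of polynomial degree can approximate Max-3SAT better than $7/8$.

\item \emph{Evaluation.} Interior point methods need to evaluate $h$. For NP-hard problems one should not expect this to be possible efficiently. It would be interesting to find a problem in P where a polynomial of this kind has small arithmetic circuits while semidefinite relaxations fail.

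\item \emph{The degree.} We did not optimize the exponent $60$. Can the dependence on $1/\epsilon$ in Theorem~\ref{thm:I} be made polylogarithmic?
\end{itemize}

\end{document}
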